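\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\C{\mathbb C}
\def\LL{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[A Picard theorem for Gauss maps of arbitrary surfaces]
{A Picard theorem for the Gauss map of complete surfaces in $\R^m$ with square integrable mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the total curvature of an arbitrary complete surface in $\R^m$ by its Willmore energy and the number of points at which its Gauss map meets a fixed set of more than $m(m+1)/2$ hyperplanes in general position. In $\R^3$ five normal directions suffice, and the bound is explicit.
\end{abstract}
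\maketitle

\section{Introduction}
This paper is devoted to the following estimate, in which no differential equation is imposed on the surface. Surfaces are smooth, connected, oriented and without boundary. We write $A$ for the second fundamental form, $H$ for its trace, and $dS$ for the area element.

\begin{theorem}[Main Theorem]
Let $L_1,\dots,L_q$ be hyperplanes in general position in $\P^{m-1}(\C)$, where $m\ge3$ and $q>m(m+1)/2$. There is a constant $C$, depending only on these hyperplanes, such that every complete immersed surface $x:M\to\R^m$ satisfies
\begin{equation}\label{main}
\int_M|A|^2\,dS\le C\Big(\int_M|H|^2\,dS+n\Big),
\end{equation}
where $n$ is the number of points of $M$, counted without multiplicity, that the generalized Gauss map sends into $L_1\cup\dots\cup L_q$.
\end{theorem}

Nothing is assumed about the topology, the area growth or the properness of the surface. When the right side of \eqref{main} is finite, finite topology and properness follow (see Theorem 2.4). The case $H\equiv0$, $n=0$ is the Picard theorem of minimal surface theory:

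\begin{theorem}[Fujimoto \cite{F1,F2}, Ru \cite{R1}]
A complete minimal surface in $\R^m$ is a plane if its generalized Gauss map omits more than $m(m+1)/2$ hyperplanes in general position, or if $m=3$ and its unit normal omits five values.
\end{theorem}

The case $H\equiv0$, $n<\infty$ corresponds to a second known result:

\begin{theorem}[Mo and Osserman \cite{MO}, Mo \cite{M}, Ru \cite{R2}]
If the Gauss map of a complete minimal surface meets such a set of hyperplanes, or of five values, only finitely often, then the surface has finite total curvature.
\end{theorem}

These theorems rest on the holomorphy of the Gauss map, which is equivalent to $H\equiv0$. The problem we settle is whether the same conditions on the Gauss map force finite total curvature on a general surface. Since $|H|^2\le2|A|^2$, it is necessary that the Willmore energy $\int|H|^2dS$ be finite. Theorem 1.1 shows that this is also sufficient.

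The earlier results known to us that pass from $H\in L^2$ to $A\in L^2$ need global information about the surface. Luo and Sun \cite{LS}, improving a theorem of Chen and Lamm \cite{CL}, treated entire graphs in $\R^3$, whose normals omit a whole hemisphere. Ilmanen's local Gauss--Bonnet estimate \cite{I} requires bounds on genus and area. Zhou \cite{Zh} assumes properness and a relation between the number of ends and the density at infinity.

The number $m(m+1)/2$ cannot be lowered. For every $m\ge3$ there is a nonflat complete minimal surface whose Gauss map omits that many hyperplanes in general position, by Fujimoto \cite{F2} for odd $m$ and Katsuta \cite{Ka} for all even $m$.

\bigskip
For $m=3$ we obtain an explicit inequality for the classical Gauss map.

\begin{theorem}
Let $a_1,\dots,a_q$ be distinct unit vectors in $\R^3$, $q\ge5$. Let $x:M\to\R^3$ be a complete immersed surface, and let $n$ be the number of points at which its unit normal is one of the $a_i$. Then
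\begin{equation}\label{three}
\int_M|A|^2\,dS\le\int_M|H|^2\,dS+\frac{8\pi n}{q-4}.
\end{equation}
If $n=0$ the two integrals are equal. If in addition they are finite and $M$ is not compact, then $M$ is conformally the plane, and its end has multiplicity one.
\end{theorem}

Scherk's surface omits four normals, so no such inequality holds for $q=4$.

Theorem 1.2 is an ingredient of our proof. It enters through the rescaling method that Ros \cite{Ro} and Osserman and Ru \cite{OR} used for curvature estimates on minimal surfaces. Here the method is applied to the size of conformal charts, since the curvature has no pointwise bound. The other ingredient is an averaged Schwarz lemma for the Gauss map whose error is linear in the Willmore energy. Together they bound the area of the Poincar\'e metric of the punctured surface.

\section{Preliminary theorems and lemmas}
We collect here the notation, the results to be quoted, and three lemmas that do not involve surfaces.

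The open disk with center $z$ and radius $r$ is $D(z,r)$. We put $D_r=D(0,r)$ and $D=D_1$. A subscript $h$ refers to the complete conformal metric of curvature $-1$. For a subset $U$ of an immersed surface let
\[E(U)=\int_U|A|^2dS,\qquad W(U)=\int_U|H|^2dS.\]
Both are unchanged by dilations of $\R^m$. The Gauss curvature satisfies $2K=|H|^2-|A|^2$ and $2|K|\le|A|^2$.

In a conformal coordinate write $ds=\lambda|dz|$ and $\Phi=\partial x/\partial z$. Then
\begin{equation}\label{phi}
|\Phi|^2=\tfrac12\lambda^2,\qquad \Phi_{\bar z}=\tfrac14\lambda^2H,\qquad \Delta\log|\Phi|=-K\lambda^2 .
\end{equation}
The generalized Gauss map is $g=[\Phi]$. It takes values in the quadric $Q=\{\sum Z_i^2=0\}\subset\P^{m-1}(\C)$. For any smooth local lift $\Psi$ of a map $g$ into $Q$, the quantities
\[a(g)=\frac{|\Psi\wedge\Psi_z|^2}{|\Psi|^4},\qquad b(g)=\frac{|\Psi\wedge\Psi_{\bar z}|^2}{|\Psi|^4}\]
are independent of the lift. For a Gauss map,
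\begin{equation}\label{ab}
|A|^2\lambda^2=4(a+b),\qquad -K\lambda^2=2(a-b).
\end{equation}
Thus $-K\,dS=g^*\omega$, where $\omega=i\partial\bar\partial\log|Z|^2$ is a closed form with periods in $2\pi\mathbb Z$.

\begin{definition}
A set $\LL$ of $q$ hyperplanes is {\bf admissible} if either

(a) they are in general position and $q>m(m+1)/2$, or

(b) $m=3$ and they are the tangent lines to the conic $Q$ at $q\ge5$ distinct points.

\noindent A holomorphic map from a connected Riemann surface to $Q$ is {\bf exceptional} if each hyperplane of $\LL$ either contains its image or is disjoint from it.
\end{definition}

For $m=3$ the conic $Q$ is the sphere of unit normals, so (b) is the situation of Theorem 1.4. We fix an admissible $\LL$. The letter $C$ denotes constants depending only on $\LL$, unless other dependence is indicated.

We need Theorem 1.2 in the following form. Case (b) is in \cite{F1}. Case (a) is \cite[Theorem 2.3]{OR}, applied in the intersection of those hyperplanes that contain the image.

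\begin{theorem}
If the Gauss map of a complete minimal surface is exceptional, then it is constant.
\end{theorem}

For a holomorphic map $f:D_R\to\P^N(\C)$, $0<R\le\infty$, with a nowhere zero holomorphic lift $G$, put
\begin{gather*}
T_f(r)=\frac1{2\pi}\int_0^{2\pi}\log|G(re^{it})|\,dt-\log|G(0)|,\\
c_f=\inf\Big\{c>0:\int_0^Re^{cT_f(r)}dr=\infty\Big\}\in[0,\infty].
\end{gather*}
If $R=\infty$ then $c_f=0$. For omitted hyperplanes, the Cartan--Nochka theorem on a disk reads as follows.

\begin{theorem}[see Ru and Sibony {\cite[Theorem 1.7]{RS}}]
If the image of $f$ spans a projective subspace of dimension $t\ge1$ and omits $q$ hyperplanes in general position, then
\[q\le(2N-t+1)(1+tc_f/2).\]
\end{theorem}

The next two theorems concern surfaces with $A\in L^2$.

\begin{theorem}[M\"uller and \v Sver\'ak \cite{MS}; see {\cite[Corollary 2.4]{KL}}]
If a conformal immersion of a disk $B$ has $E(B)\le\pi$, then there is a function $v$ on $B$ with $\Delta v=-K\lambda^2$ and $\sup|v|\le CE(B)$.
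\end{theorem}

\begin{theorem}[Huber \cite{H}, White \cite{W}, M\"uller and \v Sver\'ak \cite{MS}]
A complete surface with $E(M)<\infty$ is properly immersed. It is conformally a closed Riemann surface $\overline M$, of genus $\gamma$, with a finite number $e\ge0$ of points removed. The ends have integer multiplicities $d_i\ge1$, and
\[\int_MK\,dS=2\pi(2-2\gamma-e-d),\qquad d=d_1+\dots+d_e.\]
\end{theorem}

For Theorem 1.4 we shall also use a topological inequality.

\begin{theorem}[Kneser \cite{Kn}]
If $F:S\to S'$ is a continuous map of nonzero degree between closed oriented surfaces and $\chi(S')<0$, then $\chi(S)\le|\deg F|\,\chi(S')$.
\end{theorem}

Our first lemma extends the theorems of Montel and Hurwitz to almost holomorphic maps.

\begin{lemma}
Let $\Psi_j$ be smooth maps from a plane domain to $\C^m$. Suppose that they are locally uniformly bounded and that $(\Psi_j)_{\bar z}\to0$ in $L^2_{loc}$. Then a subsequence converges in $W^{1,2}_{loc}$ and almost everywhere to a holomorphic map $\Psi$. If $\ell$ is a linear form and no $\ell\circ\Psi_j$ has a zero, then $\ell\circ\Psi$ has no zero or vanishes identically.
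\end{lemma}
\begin{proof}
For compactly supported $f$ we have $\|f_z\|_2=\|f_{\bar z}\|_2$. Applied to $\chi\Psi_j$, with $\chi$ a cutoff function, this gives local $W^{1,2}$ bounds, so a subsequence converges in $L^2_{loc}$ and almost everywhere. Applied to $\chi(\Psi_j-\Psi_i)$, it then gives convergence in $W^{1,2}_{loc}$.

Suppose that $\ell\circ\Psi$ has an isolated zero. By Fubini's theorem a further subsequence converges in $W^{1,2}$, hence uniformly, on almost every small circle about it. On such a circle $\ell\circ\Psi_j$ has winding number zero while $\ell\circ\Psi$ has positive winding number, which is impossible.
\end{proof}

The second lemma is a Schwarz lemma in the mean. It is essential that the constant in it is less than $1$.

\begin{lemma}
Every exceptional map defined on $\C$ is constant. Moreover, there are a number $\theta_0<1$ and a continuous radial function $k\ge0$ with compact support in $D$ such that $\int_Dk\,dS_h=1$ and
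\[\int_D2a(g)\,k\;d^2z\le\theta_0\]
for every exceptional map $g:D\to Q$. Here $d^2z$ is Euclidean area.
\end{lemma}
\begin{proof}
We first show that a nonconstant exceptional map on $D$ or $\C$ has $c_g\ge c_0:=1+2/m^2$. In case (a), let the image lie in exactly $s$ of the hyperplanes. Their intersection is a $\P^N$ with $N=m-1-s\ge1$. In it $g$ omits $q-s\ge(N+1)(N+2)/2+1$ hyperplanes in general position. For integers $1\le t\le N$ we have
\[(2N-t+1)(t+2)\le(N+1)(N+2),\qquad(2N-t+1)t<m^2,\]
so Theorem 2.2 gives $c_g\ge c_0$. In case (b), $g$ is a map $f$ into $\P^1$ omitting five points, followed by a quadratic parametrization of $Q$. Then $c_f\ge3$ and $T_g=2T_f+O(1)$, so $c_g\ge3/2>c_0$.

This proves the first assertion. By Hurwitz's theorem, locally uniform limits of exceptional maps are exceptional. The rescaling lemma of Zalcman \cite{Za} and Brody \cite{B} therefore shows that the exceptional maps on $D$ form a compact family. This family is invariant under automorphisms of $D$.

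Put $\Lambda(z)=-\log(1-|z|^2)$. Then $\Delta_h\Lambda=1$, and $\Lambda$ is $1$-Lipschitz for the hyperbolic distance. Fix $\beta\in(1/c_0,1)$. For each exceptional $g$ there is an $r\in(0,1)$ with $T_g(r)<\beta\Lambda(r)$, since otherwise $c_g\le1/\beta$. By compactness, finitely many values of $r$ suffice for all $g$. Let $R_0$ be the largest of the corresponding hyperbolic radii.

Given $g$, with lift $G$, put $U=\log|G|-\beta\Lambda$. Composing $\Lambda$ with an automorphism of $D$ changes it by a harmonic function. Hence every $z\in D$ is the center of a hyperbolic circle of radius at most $R_0$ on which the mean of $U$ is strictly less than $U(z)$. By compactness and invariance, also $\Delta_hU\le C$.

Let $r<1$, and subtract from $U$ the harmonic function on $D_r$ with the same boundary values. Call the difference $V$. The mean value inequality shows that $V$ attains its minimum within hyperbolic distance $R_0$ of $\partial D_r$. The maximum principle gives $V(z)\ge-C(\Lambda(r)-\Lambda(z))$. So the minimum is at least $-CR_0$, and
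\[T_g(r)-\beta\Lambda(r)=-V(0)\le CR_0.\]
We can thus fix $r$ and $\beta'<1$ with $T_g(r)\le\beta'\Lambda(r)$ for all exceptional $g$. By Jensen's formula, the function $k_0=\log^+(r/|z|)/(2\pi\Lambda(r))$ satisfies $\int k_0\,dS_h=1$ and $\int2a(g)k_0\,d^2z\le\beta'$. To obtain $k$, truncate $k_0$ at a large height and normalize its integral.
\end{proof}

The last lemma decomposes the complement of a finite set into a number of pieces proportional to its cardinality. It is akin to the well-separated pair decomposition of Callahan and Kosaraju \cite{CK}.

\begin{lemma}
Let $P\subset\C$ be a set of $N$ points containing $2$ and $-2$, and let $\delta(z)=\dist(z,P)$. Then $D\setminus P$ is covered by

(i) at most $N$ sets $X\subset D$ with $\diam X\le4000\inf_X\delta$, and

(ii) at most $2N$ disjoint annuli $\{r<|z-p|<r'\}\subset D_9$, $r\ge0$, on each of which $\delta(z)\ge|z-p|/2$.
\end{lemma}
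\begin{proof}
For a nonempty proper subset $S$ of $P$, put $\sigma_S=\dist(S,P\setminus S)$, and call $S$ a cluster if $\sigma_S>\diam S$. Two clusters $S,S'$ are nested or disjoint, for otherwise $\sigma_S\le\diam S'$ and $\sigma_{S'}\le\diam S$. So there are at most $2N$ clusters. For each one choose $p_S\in S$ and set
\[Y_S=\{2\diam S<|z-p_S|<\min(\sigma_S/2,4)\}.\]
On $Y_S$ we have $\delta(z)\ge|z-p_S|/2$. These annuli are disjoint. Indeed, if $S$ and $S'$ are disjoint, then $|p_S-p_{S'}|\ge\max(\sigma_S,\sigma_{S'})$. If $S\subsetneq S'$, then $\sigma_S\le\diam S'$, so $Y_S\subset D(p_{S'},\frac32\diam S')$. For (ii) we take those $Y_S$ that meet $D$.

Order $P$ as $p_1,\dots,p_N$, taking each $p_i$, $i\ge2$, as far as possible from its predecessors. Let $r_i$ be its distance from them, and put $r_1=\infty$. For (i) we take
\[X_i=\{z\in D:|z-p_i|\le100r_i,\ \delta(z)\ge r_i/20\},\qquad i\ge2.\]

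Let $z\in D\setminus P$ and $r=\delta(z)<3$. The $r_i$ are nonincreasing; let $j$ be the last index with $r_j\ge r/10$. Every point of $P$ is within $r/10$ of one of $p_1,\dots,p_j$. If two of these $j$ points lie in $D(z,10r)$, the later one, $p_i$, has $r/10\le r_i\le20r$, and $z\in X_i$. Otherwise $S=P\cap D(z,9r)$ has diameter at most $r/5$. Then $S\ne P$, the points of $S$ are at distance between $r$ and $6r/5$ from $z$, and $\sigma_S>7r$. So $S$ is a cluster and $z\in Y_S$.
\end{proof}

\section{Proof of the main theorem}
We prove \eqref{main} for every admissible $\LL$, and then deduce Theorem 1.4. An immersion is said to \emph{omit $\LL$} if its Gauss map meets no hyperplane of $\LL$. We begin with a compactness property of such immersions.

\begin{lemma}
Let $\Omega\subset\C$ be a domain. Let $x_j$ be conformal immersions omitting $\LL$, defined on any given compact subset of $\Omega$ for large $j$, with $W_j\to0$ on compact subsets. Then there is an exceptional map $g:\Omega\to Q$ such that, along a subsequence,
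\[|A_j|^2\lambda_j^2\to4a(g),\qquad-K_j\lambda_j^2\to2a(g)\qquad\text{in }L^1_{loc}(\Omega).\]
\end{lemma}
\begin{proof}
Assume first that every point lies in a disk $B\Subset\Omega$ with $E_j(B)\le\pi$ for large $j$. Take $v_j$ on $B$ from Theorem 2.3. By \eqref{phi}, $\log|\Phi_j|-v_j$ is the real part of a holomorphic function $f_j$. The lift $\Psi_j=e^{-f_j}\Phi_j$ of the Gauss map satisfies
\[C^{-1}\le|\Psi_j|\le C,\qquad|(\Psi_j)_{\bar z}|\le C\lambda_j|H_j|.\]
By Lemma 2.1 a subsequence converges in $W^{1,2}_{loc}(B)$ and almost everywhere to a nowhere zero lift of an exceptional map. Cover $\Omega$ by countably many such disks and take a diagonal subsequence. The Gauss maps converge almost everywhere, so the local limits define one holomorphic map $g$. It is exceptional by the identity theorem. The conclusion follows from \eqref{ab}.

We now show that the assumption always holds. Suppose that it fails at the center of a closed disk $B_0\subset\Omega$. Let $t_j$ be the least $t\le1/2$ such that
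\[E_j\big(D(z,t\dist(z,\partial B_0))\big)=\pi\]
for some $z=z_j\in B_0$. Along a subsequence $t_j$ exists and tends to $0$. Introduce the coordinate $\zeta$ by $z=z_j+t_j\dist(z_j,\partial B_0)\zeta$. In this coordinate the immersions are defined for $|\zeta|<1/t_j$, with $W_j\to0$ and $E_j(D)=\pi$. By the minimality of $t_j$, each fixed disk of radius $1/2$ has $E_j\le\pi$ for large $j$. The first part of the proof gives an exceptional map $g$ on $\C$ with $\int_D4a(g)=\pi$. This contradicts Lemma 2.2.
\end{proof}

Arguing by contradiction and scaling, we obtain from Lemma 3.1 an $\varepsilon>0$ such that every conformal immersion of $D(z,2s)$ omitting $\LL$ satisfies
\begin{equation}\label{small}
W(D(z,2s))<\varepsilon\quad\Longrightarrow\quad E(D(z,s))\le C.
\end{equation}
The next two lemmas remove the smallness assumption.

\begin{lemma}
Let $x$ be a conformal immersion of $Y=\{r<|z|<r'\}$, $r\ge0$, omitting $\LL$. Suppose that $E\le C_0$ on every concentric subannulus of the form $\{t<\log|z|<t'\}$ with $t'-t\le1$. Then $E(Y)\le C(1+W(Y))$, where $C$ depends also on $C_0$.
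\end{lemma}
\begin{proof}
After exhausting $Y$, scaling, and discarding one short subannulus, we may assume that $Y$ is made up of the rings $Y_l=\{l<\log|z|<l+1\}$, $0\le l<l_1$. Let $\eta>0$ be a small constant, to be fixed below.

There are $l_0\in\mathbb N$ and $\varepsilon_0>0$ with the following property: if the annulus $\{|\log|z|-l|<l_0\}$ lies in $Y$ and has $W<\varepsilon_0$, then $E(Y_l)\le\eta$. Otherwise we could pull a sequence of counterexamples back by $z=e^{l+\zeta}$ and apply Lemma 3.1 with $\Omega=\C$, obtaining a nonconstant exceptional map on $\C$. Call $l$ good if it satisfies this condition, and bad if not. There are at most $C(1+W(Y))$ bad indices. Their rings therefore contribute at most $C(1+W(Y))$ to $E(Y)$, and they divide the good indices into at most $C(1+W(Y))$ runs of consecutive integers.

For each good $l$, by \eqref{ab} and the Cauchy--Schwarz inequality, there is a concentric circle $\Gamma_l\subset Y_l$ whose image under $g$ has Fubini--Study length at most $C\sqrt\eta$. Span this loop by the geodesic cone from one of its points. The integral $\alpha_l$ of $\omega$ over the cone satisfies $|\alpha_l|\le C\eta$. If $l$ and $l+1$ are good and $Y'$ is the annulus between $\Gamma_l$ and $\Gamma_{l+1}$, then
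\[\int_{Y'}g^*\omega-(\alpha_{l+1}-\alpha_l)\]
is a period of $\omega$ of absolute value at most $C\eta$. The constants in this paragraph depend only on $m$, and we fix $\eta$ so small that this period must vanish.

Summing along a run, we find $|\int K\,dS|\le C\eta$ between its first and last circles. Since $|A|^2=|H|^2-2K$, we have $E\le W+C\eta$ on the union of the rings of the run. Adding over the runs proves the lemma.
\end{proof}

\begin{lemma}
If $0<r<r'$, every conformal immersion of $D_{r'}$ omitting $\LL$ satisfies $E(D_r)\le C(1+W(D_{r'}))$, where $C$ depends also on $r/r'$.
\end{lemma}
\begin{proof}
By scaling and covering, it is enough to treat $r=1$, $r'=100$. We may assume that $W=W(D_{100})$ is finite. Choose successively disjoint open disks in $D_{50}$, each with Willmore energy at least $\varepsilon$ and each of least possible radius, for as long as this can be done. There are at most $W/\varepsilon$ of them. Let $P$ consist of their centers and $\pm2$, and let $\delta=\dist(\cdot,P)$.

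A disk $D(z,s)\subset D_{50}$ with Willmore energy at least $\varepsilon$ meets a chosen disk of radius at most $s$, so $\delta(z)<2s$. Hence \eqref{small} gives
\[E(D(z,\delta(z)/4))\le C\qquad(z\in D_9\setminus P).\]
Apply Lemma 2.3. Each set of type (i) is covered by a bounded number of these disks. The same is true of each subannulus of logarithmic width at most $1$ in an annulus $Y$ of type (ii), so Lemma 3.2 applies to $Y$. As the annuli are disjoint,
\[E(D)\le C\,\#P+C\sum_YW(Y)\le C(1+W).\qedhere\]
\end{proof}

We can now extend Lemma 2.2 to Gauss maps that are not holomorphic.

\begin{lemma}
There are $\theta<1$ and $R<1$ such that every conformal immersion of $D$ omitting $\LL$ satisfies
\[\int_Dk|A|^2\,dS\le C(1+W(D_R)),\qquad-\int_DkK\,dS\le\theta+CW(D_R).\]
\end{lemma}
\begin{proof}
The first inequality holds by Lemma 3.3 whenever $D_R$ contains the support of $k$. Fix $\theta\in(\theta_0,1)$. There are such an $R$ and an $\varepsilon'>0$ for which $W(D_R)<\varepsilon'$ implies $-\int kK\,dS\le\theta$. Otherwise Lemma 3.1, with $\Omega=D$, would produce an exceptional map violating Lemma 2.2. If $W(D_R)\ge\varepsilon'$, the second inequality follows from the first.
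\end{proof}

So far completeness has played no part. It enters through the next lemma. Let $F$ be a closed subset of an immersed surface $M$. A \emph{good chart of radius $r$ at $p$} is an injective holomorphic map $\varphi:D_r\to M\setminus F$ with $\varphi(0)=p$ such that the conformal factor of $x\circ\varphi$ lies in $[1/2,2]$. Let $\rho(p)$ be the supremum of the radii of good charts at $p$.

\begin{lemma}
There are $\varepsilon_1,c>0$, depending only on $\LL$, with the following property. If $M$ is complete, the immersion omits $\LL$ on $M\setminus F$, and $W(M\setminus F)<\varepsilon_1$, then
\[\rho(p)\ge c\dist(p,F)\qquad(p\in M\setminus F).\]
For empty $F$ this means $\rho\equiv\infty$.
\end{lemma}
\begin{proof}
If the lemma is false, there are surfaces $M_j$, sets $F_j$ and points $p_j'$ such that $W(M_j\setminus F_j)\to0$ and $2j\rho(p_j')<\dist(p_j',F_j)$. As in \cite{Ro,OR}, we move the base points so as to obtain a complete limit.

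Start from $p=p_j'$. If some point within distance $j\rho(p)$ of $p$ has $\rho<\rho(p)/2$, replace $p$ by it, and repeat. All the points considered lie in the closed ball of radius $2j\rho(p'_j)$ about $p_j'$. This ball is a compact subset of $M_j\setminus F_j$, so $\rho$ has a positive lower bound on it, and the process stops at some $p_j$. After a dilation of $\R^m$ we have
\begin{equation}\label{pick}
\rho(p_j)=1,\qquad\rho\ge1/2\ \text{ on the geodesic ball }B(p_j,j).
\end{equation}

An immersed sphere has $W\ge2\int K\,dS=8\pi$. So for large $j$ the component of $M_j\setminus F_j$ containing $p_j$ has a universal covering $\pi_j$ defined on a disk or plane $\Omega_j\subset\C$. Let $\lambda_j$ be the conformal factor of $y_j=x_j\circ\pi_j-x_j(p_j)$. We arrange that $\pi_j(0)=p_j$ and $\lambda_j(0)=1$.

If $\pi_j(z)\in B(p_j,j)$, a good chart of radius $1/3$ at this point lifts to a univalent map $\psi:D_{1/3}\to\Omega_j$ with $\psi(0)=z$ and $(\lambda_j\circ\psi)|\psi'|\in[1/2,2]$. Koebe's covering and distortion theorems give absolute constants $c_1,C_1>0$ such that, for these $z$,
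\begin{equation}\label{koebe}
\begin{gathered}
D(z,c_1/\lambda_j(z))\subset\Omega_j,\text{ and on this disk}\\
\pi_j\text{ is injective and }C_1^{-1}\le\lambda_j/\lambda_j(z)\le C_1.
\end{gathered}
\end{equation}

Pass to a subsequence along which $\sup_B|\log\lambda_j|$ has a limit in $[0,\infty]$ for every disk $B$ with rational center and radius. The supremum is taken to be $\infty$ if $B\not\subset\Omega_j$. By \eqref{koebe}, the union of the disks with finite limit contains $0$. Let $\Omega$ be its component containing $0$.

On a compact subset of $\Omega$ the functions $\log\lambda_j$ are eventually uniformly bounded, and the points $\pi_j(z)$ stay at bounded distance from $p_j$. Thus \eqref{koebe} applies there, $\pi_j$ has bounded multiplicity, and the Willmore energy of $y_j$ tends to $0$. By \eqref{phi} and Lemma 2.1, a subsequence of the $y_j$ converges, locally uniformly and in $W^{2,2}_{loc}$, to a conformal minimal immersion $y:\Omega\to\R^m$ with exceptional Gauss map. Its conformal factor $\lambda$ is the limit of the $\lambda_j$ almost everywhere.

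We check that $y$ is complete. Let $z\in\Omega$. By \eqref{koebe} and the continuity of $\lambda$, every limit point of $\lambda_j(z)$ lies between $\lambda(z)/C_1$ and $C_1\lambda(z)$. By \eqref{koebe} again, the disk about $z$ of radius $c_1/(2C_1\lambda(z))$ lies in $\Omega$, and $\lambda\ge\lambda(z)/C_1^2$ on it. So the closed metric balls of some fixed radius are all compact, which implies completeness.

By Theorem 2.1, $y$ is a local isometry into a plane. Being complete, it is a covering, hence a conformal diffeomorphism onto that plane. Therefore $\Omega=\C$, $y$ is affine, and $\lambda$ is constant. It follows from \eqref{ab} that $E_j\to0$ on every fixed disk. By Theorem 2.3, $\log\lambda_j$ differs there from a harmonic function by a term tending uniformly to $0$. Since $\log\lambda_j\to\log\lambda$ in $L^1_{loc}$, the convergence is locally uniform.

Finally, $\pi_j$ is injective on any fixed disk for large $j$. Indeed, two distinct points of that disk with the same image are a definite distance apart by \eqref{koebe}, and in the limit they would contradict the injectivity of $y$. So for large $j$ the map $\zeta\mapsto\pi_j(\zeta/\lambda)$ is a good chart of radius $2$ at $p_j$. This contradicts \eqref{pick}.
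\end{proof}

\bigskip
\noindent{\sl Proof of the Main Theorem.}
We may assume that $n$ and $W=W(M)$ are finite. Let $Z\subset M$ consist of the $n$ points at which the Gauss map meets $\LL$ and three further points. Then $M'=M\setminus Z$ is covered by the disk and has a Poincar\'e metric $ds_h$. Write $ds=e^uds_h$, so that
\[\Delta_hu=-Ke^{2u}-1.\]

For $p\in M'$ let $\pi_p:D\to M'$ be a universal covering with $\pi_p(0)=p$. For a function $f$ on $M'$ put
\[(k*f)(p)=\int_Dk\,(f\circ\pi_p)\,dS_h.\]
On the hyperbolic plane this is convolution with a function of the distance. It therefore commutes with $\Delta_h$. Its kernel on $M'$ is symmetric, so $\int_{M'}k*f\,dS_h=\int_{M'}f\,dS_h$ for $f\ge0$. In the same way, if $\mu(p)$ is the Willmore energy of $x\circ\pi_p$ on $D_R$, then $\int_{M'}\mu\,dS_h=CW$. Put $w=k*u$. Lemma 3.4, applied to $x\circ\pi_p$, gives
\begin{equation}\label{key}
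\Delta_hw\le-(1-\theta)+C\mu,\qquad k*(|A|^2e^{2u})\le C(1+\mu).
\end{equation}
To integrate the first inequality we need the behavior of $w$ at infinity in $M$ and near $Z$.

\bigskip
Suppose that $M$ is not compact. We claim that $w(p)\to+\infty$ as $p$ leaves every compact subset of $M$. Choose a compact set $F\supset Z$ with $W(M\setminus F)<\varepsilon_1$. The Schwarz lemma, applied to good charts, gives $e^{u}\ge\rho/4$ on $M\setminus F$. So $u\to+\infty$ by Lemma 3.5. Given $T$, take a compact set $F'\subset M$, with $Z$ in its interior, outside which $u>T$. Let $R'$ be the hyperbolic radius of $D_R$. The points within hyperbolic distance $R'$ of $\partial F'$ form a compact set $F''$. If $p\notin F'\cup F''$, then $\pi_p(D_R)$ is disjoint from $F'$, so $w(p)>T$. The claim follows.

Each point of $Z$ has a punctured neighborhood of the form
\[\{\tau=\xi+i\eta:\eta>\eta_0\}/2\pi\mathbb Z,\qquad ds_h=|d\tau|/\eta,\]
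and $e^{i\tau}$ extends to a holomorphic coordinate on $M$. Since $ds$ is smooth and positive at the puncture, $u=-\eta+O(\log\eta)$. The function $\eta$ is harmonic, so it is unchanged by radial averaging. Hence also
\begin{equation}\label{cusp}
w=-\eta+O(\log\eta).
\end{equation}

For large $s$ define a function $\phi$ on $M'$ as follows. In each of these $n+3$ cusps, $\phi=2-\eta/s$ for $s\le\eta\le2s$ and $\phi=0$ for $\eta\ge2s$. Elsewhere $\phi=1$. Let $T$ be a regular value of $w$ greater than the maximum of $w$ on the bands $s\le\eta\le2s$. The set $G=\{w\le T\}\cap\operatorname{supp}\phi$ is compact, by the claim. The outward derivative of $w$ on $\{w=T\}$ is positive. Green's formula and \eqref{cusp} therefore give
\[\int_G\phi\,\Delta_hw\,dS_h\ge-\int_G\langle\nabla\phi,\nabla w\rangle\,dS_h=-2\pi(n+3)+O\Big(\frac{\log s}s\Big).\]
Combine this with \eqref{key}, and let first $T$ and then $s$ tend to infinity. We obtain
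\[(1-\theta)\int_{M'}dS_h\le2\pi(n+3)+CW.\]
Integrating the second inequality of \eqref{key} now yields
\[E(M)\le C(1+n+W).\]
This proves \eqref{main} unless $n=0$ and $W<\varepsilon_1$.

\bigskip
In the remaining case, Lemma 3.5 with $F$ empty provides good charts $\varphi$ of arbitrarily large radius $r$ at a fixed point $p$. For $s<r$ the set $\varphi(D_s)$ contains $B(p,s/2)$. Let $\chi$ be a function with $0\le\chi\le1$, compactly supported in $D_r$ and equal to $1$ on $D_s$. In a good chart $|\Phi|$ is bounded above and below, so \eqref{phi} and \eqref{ab} give
\[E(B(p,s/2))\le C\int|\nabla(\chi\Phi)|^2\le C\int|(\chi\Phi)_{\bar z}|^2\le CW+C\int|\nabla\chi|^2.\]
For logarithmic cutoff functions the last integral tends to $0$ as $r\to\infty$. Letting $s\to\infty$ afterwards, we get $E(M)\le CW$. \qed

\bigskip
\noindent{\sl Proof of Theorem 1.4.}
If $W(M)$ is infinite, so is $E(M)$. We may therefore assume that $W(M)$ and $n$ are finite. The preceding proof, in case (b) of Definition 2.1, gives $E(M)<\infty$. In the notation of Theorem 2.4, put
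\[\kappa=-\frac1{4\pi}\int_MK\,dS=\gamma-1+\frac{e+d}2,\]
so that $E(M)=W(M)+8\pi\kappa$. We show that
\begin{equation}\label{deg}
\kappa>0\quad\Longrightarrow\quad(q-4)\kappa\le n-d,
\end{equation}
which implies \eqref{three}.

The unit normal $\nu$ has finite Dirichlet integral $E(M)$. Hence about each puncture of $\overline M$ there are shrinking coordinate circles whose images under $\nu$ have lengths tending to $0$. We may assume that these images converge to a point $b\in S^2$, and that the punctured disks bounded by the circles contain no point of $\nu^{-1}\{a_i\}$ in their closures. Inside such a circle, replace $\nu$ by the geodesic cone with vertex $b$. The areas of the cones tend to $0$. For small enough circles we thus get a continuous map $F:\overline M\to S^2$ of degree $-\kappa$. In each new disk only the center can be mapped to one of the $a_i$. So $F^{-1}\{a_1,\dots,a_q\}$ consists of $N\le n+e$ points.

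Choose small disjoint open disks about the $a_i$, and let $S'$ be their complement in $S^2$. Remove from $\overline M$ small disks about the $N$ points, with closures mapped into the chosen disks, and call the remainder $S$. Follow $F$ by the radial retraction of $S^2\setminus\{a_1,\dots,a_q\}$ onto $S'$. This gives a map $(S,\partial S)\to(S',\partial S')$ of degree $-\kappa$. If $\kappa>0$, Theorem 2.5 applied to the doubled surfaces yields
\[(q-2)\kappa\le2\gamma-2+N\le2\kappa-d+n,\]
and \eqref{deg} follows.

Now let $n=0$. If $M$ is compact, then $\nu$ is not onto, so $\kappa=0$. If $M$ is not compact, then $d\ge e\ge1$, so $\kappa\ge0$, and \eqref{deg} again gives $\kappa=0$. In both cases $E(M)=W(M)$. In the second, $\gamma=0$ and $e=d=1$. \qed

\begin{remark}
Inequality \eqref{deg} is sharp for every $q\ge5$. For the catenoid, with its two limiting normals among the $a_i$, we have $\kappa=1$, $d=2$ and $n=q-2$.
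\end{remark}

\end{document}
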